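\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}\renewcommand{\P}{\mathbb P}
\newcommand{\cL}{\mathcal L}\newcommand{\cK}{\mathcal K}\newcommand{\cP}{\mathcal P}
\newcommand{\cC}{\mathcal C}\newcommand{\cS}{\mathcal S}\newcommand{\cG}{\mathcal G}
\newcommand{\cZ}{\mathcal Z}\newcommand{\sM}{\mathsf M}
\newcommand{\Ap}{\mathcal A^{\mathrm{per},R}}\newcommand{\Lc}{\mathcal L^{\mathrm{cone}}}
\newcommand{\bx}{\mathbf x}\newcommand{\by}{\mathbf y}\newcommand{\bz}{\mathbf z}
\newcommand{\ep}{\epsilon}\newcommand{\im}{\mathrm i}
\newcommand{\step}[1]{\medskip\noindent{\bf Step #1.}}
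\DeclareMathOperator{\Ai}{Ai}\DeclareMathOperator{\osc}{osc}

\title[The directed landscape on a cone]{The periodic Airy line ensembles and the KPZ equation from the directed landscape on a cone}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct the directed landscape on a cone, that is, on a circle whose circumference grows linearly in time, and show that its blow-up near the apex is the periodic directed landscape. After a logarithmic renormalization, its passage times from time $0$ to time $t$ form a random sheet, and we identify both marginals of this sheet. In the terminal point, after the addition of an independent Poisson process, it is the periodic Airy line ensemble of period $t^{1/3}$. In the initial point, it is the narrow wedge solution of the KPZ equation at time $2t$.

The first identity answers a question of Dimitrov, Sarieddine, Yang and Zhou. The second exhibits the whole fixed-time profile of the KPZ equation as a zero-temperature last passage process. It rests on a multi-point identity between $q$-TASEP and last passage percolation with geometrically discounted weights.
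\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

\subsection{Preface}

The \emph{directed landscape} $\cL$ \cite{DOV22} is the random directed metric that describes last passage percolation (LPP) at large scales. The Airy line ensemble is one of its marginals: the top $k$ parabolic curves add up to the largest total length of $k$ disjoint paths issued from the origin \cite{DZ21}.

Both objects now have periodic versions. Aggarwal, Corwin and Schmid \cite{ACS26} constructed the \emph{periodic directed landscape}, whose height functions are the periodic KPZ fixed point of \cite{BLL26}. Dimitrov, Sarieddine, Yang and Zhou \cite{DSYZ26} constructed the \emph{periodic Airy line ensembles} $\Ap$, $R>0$, and posed the problem of relating them to the periodic landscape or fixed point.

A second puzzle is older. The one-point law of $\Ap_1$, found in \cite{Joh07}, is that of the KPZ equation at a finite time plus an independent Gumbel variable \cite{ACQ11,DLMS15}. Yet the KPZ equation is a positive-temperature model and its profile is not periodic, so the two processes cannot agree.

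In this paper we show that both puzzles are resolved by letting the circumference grow.
\begin{enumerate}
\item[1.] There is a unique directed landscape on a circle whose circumference is a given nondecreasing affine function of time. Circumference $1$ gives the periodic directed landscape. Circumference $t$ gives a landscape on a cone, which near its apex looks like the periodic one (Theorem~\ref{T.land}).
\item[2.] On the cone, passage times from $(x,0)$ to $(y,t)$ exist after a logarithmic renormalization (Theorem~\ref{T.sheet}).
\item[3.] As functions of $y$, they give all the curves of $\Ap$ with $R=t^{1/3}$ (Theorem~\ref{T.airy}). So one landscape contains the ensembles of every period.
\item[4.] As functions of $x$, they give the narrow wedge solution of the KPZ equation at time $2t$ (Theorem~\ref{T.kpz}).
\end{enumerate}
The one-point coincidence thus comes from two different slices of one sheet meeting at a point.

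\subsection{Main results}

A \emph{path} is a continuous function $\pi:[s,t]\to\R$. If $\cP(x,s;y,t)$ satisfies the reverse triangle inequality, the \emph{length} $\|\pi\|_\cP$ is the infimum of $\sum_i\cP(\pi(t_{i-1}),t_{i-1};\pi(t_i),t_i)$ over partitions of $[s,t]$. For nondecreasing $\bx,\by\in\R^k$, put
\begin{equation}\label{E.multi}
\cP(\bx,s;\by,t)=\sup\sum_{i=1}^k\|\pi_i\|_\cP .
\end{equation}
Here $\pi_i$ runs from $(x_i,s)$ to $(y_i,t)$, and $\pi_1<\dots<\pi_k$ at all but finitely many times. We write $y^k=(y,\dots,y)$.

Let $\rho(t)=\rho_0+\rho_1t$ with $\rho_1\ge0$, and suppose that $I=\{t:\rho(t)>0\}$ is nonempty. Measuring space in units of $\rho(t)$ turns $\cL$ into
$$\cK^\rho(x,s;y,t)=\cL\bigl(\rho(s)x,s;\rho(t)y,t\bigr)+\rho_1\bigl(\rho(t)y^2-\rho(s)x^2\bigr),\qquad s<t\text{ in }I.$$
The last term makes the parabolic part of $\cK^\rho$ equal to $-Q$, where $Q=\rho(s)\rho(t)(y-x)^2/(t-s)$ is invariant under spatial shifts. We now make $\cK^\rho$ periodic, working on the universal cover of the circle.

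\begin{definition}\label{D.land}
A random continuous function $\cP$ with the same domain as $\cK^\rho$ is a \emph{landscape of circumference $\rho$} if the following hold.
\begin{enumerate}
\item[(P1)] Almost surely $\cP(x+1,s;y+1,t)=\cP(x,s;y,t)$, the reverse triangle inequality holds, and any $(x,s)$ and $(y,t)$ with $s<t$ are joined by a path of length $\cP(x,s;y,t)$, called a geodesic.
\item[(P2)] The functions $\cP(\cdot,s_i;\cdot,t_i)$ are independent if the intervals $(s_i,t_i)$ are disjoint.
\item[(P3)] For every compact interval $J$ of length less than $1$ and every $[a,b]\subset I$, there is $\eta>0$ with the following property. The restrictions of $\cP(\cdot,s;\cdot,s+\delta)$ and $\cK^\rho(\cdot,s;\cdot,s+\delta)$ to $\{(x,y)\in J^2:|x-y|\le\eta\}$ are at total variation distance $o(\delta)$ as $\delta\downarrow0$, uniformly in $s\in[a,b]$.
\end{enumerate}
\end{definition}

Convergence in law of functions, denoted by $\Rightarrow$, is always uniform on compact sets.

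\begin{theorem}\label{T.land}
For each $\rho$ there is a landscape $\cP^\rho$ of circumference $\rho$, unique in law. The function $\max_{j\in\Z}\cP^1(x+j,s;y,t)$ is the periodic directed landscape of \cite{ACS26}. If $\cC$ denotes $\cP^\rho$ for $\rho(t)=t$, then as $\ep\downarrow0$,
$$\ep^{-1/2}\,\cC(x,\ep+\ep^{3/2}s;\,y,\ep+\ep^{3/2}t)\Rightarrow\cP^1(x,s;y,t).$$
\end{theorem}

Undoing the change of coordinates gives the \emph{directed landscape on the cone},
$$\Lc(x,s;y,t)=\cC(x/s,s;y/t,t)-y^2/t+x^2/s,\qquad 0<s<t.$$
It is locally a directed landscape, and $\Lc+(y-x)^2/(t-s)$ is invariant under the shear $(x,t)\mapsto(x+t,t)$. To start paths at time $0$, we replace the landscape on $(0,\ep)$ by the logarithm of a heat kernel:
\begin{equation}\label{E.sheet}
\cS^k_\ep(x;y,t)=\max_{z_1\le\dots\le z_k}\Bigl[\,\sum_{i=1}^k\log\frac{e^{-(z_i-x)^2/\ep}}{\sqrt{4\pi\ep}}+\Lc(\bz,\ep;y^k,t)\Bigr].
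\end{equation}

\begin{theorem}\label{T.sheet}
For all $k\ge1$, $x\in\R$ and $t>0$, the function $\cS^k_\ep(x;\cdot,t)$ converges uniformly on $\R$, in probability, as $\ep\downarrow0$. We write the limit as $\sum_{i=1}^k\cS_i(x;\cdot,t)$.
\end{theorem}

We extend $\Ap$ periodically to $\R$. By \cite[Theorem 1.6 and Remark 1.7]{DSYZ26}, it is the unique ordered line ensemble whose values at finitely many times in $(-R/2,R/2]$ form a determinantal process with kernel
\begin{equation}\label{E.kernel}
\int_\R f_{(t-s)/R}(Rv)\Ai(x+v)\Ai(y+v)\,dv,\qquad f_h(v)=e^{-hv}\Bigl(\frac1{1+e^{-v}}-\mathbf 1_{h<0}\Bigr).
\end{equation}

\begin{theorem}\label{T.airy}
Let $\cG_1>\cG_2>\cdots$ be the atoms of a Poisson process of intensity $e^{-u}du$, independent of $\Lc$. For all $x\in\R$ and $t>0$, with $R=t^{1/3}$,
$$\bigl(\cS_k(x;x+y,t)+y^2/t+\cG_k\bigr)_{k\ge1,\,y\in\R}\overset d=\bigl(R\,\Ap_k(R^{-2}y)\bigr)_{k\ge1,\,y\in\R}.$$
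\end{theorem}

Let $\cZ$ solve the stochastic heat equation $\partial_T\cZ=\frac12\partial_x^2\cZ+\cZ\xi$ with $\cZ(0,\cdot)=\delta_0$, where $\xi$ is space-time white noise. Then $\log\cZ$ is the narrow wedge solution of the KPZ equation.

\begin{theorem}\label{T.kpz}
For all $y\in\R$ and $t>0$, in the sense of finite-dimensional distributions,
$$\bigl(\cS_1(y+x;y,t)\bigr)_{x\in\R}\overset d=\bigl(\log\cZ(2t,2x)+t/12\bigr)_{x\in\R}.$$
\end{theorem}

Theorem~\ref{T.kpz} comes from an identity for finite systems. Fix $q\in(0,1)$ and $a_1,\dots,a_n>0$. For $k\ge1$ and $1\le c\le n$, let $w_{k,c}$ be independent exponential variables of rate $a_c$, and extend them to all $c\in\Z$ by $w_{k,c+n}=q\,w_{k,c}$. Let $w[(k,c)\to(l,c')]$ be the largest total weight of a lattice path with steps $(1,0)$ and $(0,1)$ between these two points, endpoints included. The \emph{discounted passage time} is $G_l=w[(1,1)\to(l,\infty)]$, the limit as $c'\to\infty$.

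Let $(\nu_c(s))_{c\ge1}$ be $q$-TASEP with step initial data. That is, $\nu_c(0)=0$, and $\nu_c$ increases by one at rate $a_c(1-q^{\nu_{c-1}-\nu_c})$, where $\nu_0=\infty$.

\begin{theorem}\label{T.finite}
For all $m\ge1$ and $0\le s_1\le\dots\le s_m$,
$$\P(G_1\le s_1,\dots,G_m\le s_m)=\E\prod_{k=1}^m\bigl(1-q^{\nu_n(s_k)-k+1}\bigr).$$
\end{theorem}

\subsection{Proof ideas and paper outline}

Our prelimit is Brownian LPP across lines that satisfy $B(q^2u)=qB(u)$ pathwise. In the KPZ limit this dilation becomes the shear that defines the cone. The dilation fixes the whole axis $u=0$, so the model can be solved from every starting point on this axis.

Section~\ref{S.per} shows that a periodic model converges as soon as its full-space version does. Section~\ref{S.disc} solves the model. The key fact is that on self-similar lines the Pitman transform is two-to-one, with a constant Jacobian on each branch. This gives both Theorem~\ref{T.finite} and a description of the model by non-intersecting Ornstein--Uhlenbeck loops. In Section~\ref{S.lim} these two descriptions are scaled to the KPZ equation and to $\Ap$. Section~\ref{S.proofs} treats the apex. By the short-period limit of \cite{DSYZ26}, the first instants contribute only the constants $\cG_k$, and these are independent of the landscape.

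\subsection{Related works and future directions}

The idea of building periodic landscapes from full-space patches is due to \cite{ACS26}, where an extension to other space-time manifolds is proposed. Definition~\ref{D.land} is modeled on their characterization, and we give a self-contained argument that covers the cone. Its uniqueness step combines Lindeberg replacement with a random perturbation in the spirit of the isolation lemma \cite{MVV87}. Growth on cones was studied numerically in \cite{SRCC17}.

The closest precedents of our identities concern one point. Betea and Occelli \cite{BO22} wrote the peak of a cylindric plane partition as a passage time on a cylinder plus an independent variable, a discrete ancestor of $\cG_1$. Imamura, Mucciconi and Sasamoto \cite{IMS23,IMS22} matched such passage times with $q$-Whittaker measures, and hence with one-point laws of positive-temperature models. Theorem~\ref{T.finite} is a multi-point identity of this type. Liechty and Wang \cite{LW20} observed an algebraic similarity between Ornstein--Uhlenbeck loops and $q$-deformed particle systems. Proposition~\ref{P.melon} is a periodic analogue of the theorem of O'Connell and Yor \cite{OY02}; a Pitman transform for undiscounted periodic lines was introduced in \cite{CGS24}.

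Theorems~\ref{T.airy} and~\ref{T.kpz} hold for each fixed $t$, and we claim no identity jointly in $t$. We expect, but do not prove, that paths which are disjoint on the cone itself, rather than on its cover, produce the lower curves of the KPZ line ensemble.

\section{Landscapes of prescribed circumference}\label{S.per}

After recalling the full-space theory, we prove uniqueness in Section~\ref{S.uniq} and a convergence criterion in Section~\ref{S.crit}.

\subsection{Full-space input}

For continuous functions $B_i$ and $i\ge j$, let $B[(\mathbf u,i)\to(\mathbf v,j)]$ be the largest total increment collected by $k$ ordered paths from $(u_l,i)$ to $(v_l,j)$, $l\le k$. The paths move right along lines, jump to the line of next lower index, and share no horizontal segment. Throughout, $\beta=N^{-1/3}$ and line $i$ is placed at time $-i/N$. Set
\begin{equation}\label{E.LN}
\cL_N(\bx,s;\by,t)=\beta^{-1/2}B\bigl[(s+2\beta\bx,-\lfloor Ns\rfloor)\to(t+2\beta\by,-\lfloor Nt\rfloor)\bigr]-\frac{2k(t-s)}{\beta^{2}}-\frac2\beta\sum_{l}(y_l-x_l).
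\end{equation}

\begin{proposition}\label{P.full}
\leavevmode
\begin{enumerate}
\item[(i)] \cite[Corollary 10.7]{DOV22} On each bounded set, $|\cL(x,s;y,t)+\frac{(y-x)^2}{t-s}|\le\mathsf C(t-s)^{3/10}$, where $\mathsf C$ is random with finite moments of all orders.
\item[(ii)] \cite[Theorems 1.4--1.7]{DZ21} If the $B_i$ are independent Brownian motions, then $\cL_N\Rightarrow\cL$ jointly for all $k$. The limit is continuous, and the supremum in \eqref{E.multi} is always attained.
\item[(iii)] \cite[Lemma 6.7]{DZ21} For each $k$, the function $\cL(\bx,s;\by,t)+\frac{\|\by-\bx\|^2}{t-s}$ is almost surely bounded on bounded sets.
\end{enumerate}
\end{proposition}

In \cite{DZ21} the paths are disjoint at all interior times. By the composition law proved there, allowing finitely many exceptions does not change the supremum.

\subsection{Uniqueness}\label{S.uniq}

\begin{proposition}\label{P.uniq}
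Any two landscapes $\cP,\cP'$ of circumference $\rho$ have the same law.
\end{proposition}

\begin{proof}
Take $\cP$ and $\cP'$ independent. It suffices to compare their values at points $u_r=(x_r,s_r;y_r,t_r)$, $r\le m$, with rational times. Put $K=16m$. For $0\le a<K$ define the \emph{arc} $E_a=[\frac aK,\frac{a+1}K)+\Z$ and the interval $J_a=[\frac{a+1}K,1+\frac aK]$. Choose $\eta<1/K$ so that (P3) holds for both landscapes and all $J_a$.

\step1 We discretize and perturb. Let $\Delta$ divide all $s_r,t_r$, and let $\delta$ divide $\Delta$. Call $[j\Delta,(j+1)\Delta]$ a \emph{block} and $[i\delta,(i+1)\delta]$ a \emph{slab}. An \emph{$r$-chain} is a function $z:\delta\Z\cap[s_r,t_r]\to\R$ from $x_r$ to $y_r$ whose oscillation on each block is at most $\eta$. Let $\xi_{j,a}$ be independent and uniform on $[0,1]$. The \emph{score} of $z$ is
$$\sum_{\text{slabs}}\cP\bigl(z(i\delta),i\delta;z((i+1)\delta),(i+1)\delta\bigr)+\Delta^2\sum_{\text{blocks}}\sum_a\xi_{j,a}\mathbf 1\{z(j\Delta)\in E_a\}.$$
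Let $\Phi_r$ be the supremum of the scores, and define $\Phi'_r$ from $\cP'$ in the same way.

The reverse triangle inequality gives $\Phi_r\le\cP(u_r)+(t_r-s_r)\Delta$. Sampling a geodesic gives $\Phi_r\ge\cP(u_r)$ once $\Delta$ is small, whatever $\delta$ is. So it is enough to show, for fixed small $\Delta$, that the total variation distance between $(\Phi_r)$ and $(\Phi_r')$ vanishes as $\delta\downarrow0$.

\step2 We replace $\cP$ by $\cP'$ one slab at a time and show that each replacement costs $o(\delta)$, uniformly in the slab. Fix a slab in block $j$, and let $S,S'$ be its two possible contents. By (P2), they are independent of the remaining data. By (P3), periodicity and Proposition~\ref{P.full}(i), outside an event of probability $o(\delta)$,
\begin{equation}\label{E.slab}
|S+Q|\le\delta^{1/4}\quad\text{and}\quad|S'+Q|\le\delta^{1/4}\qquad\text{whenever }|x-y|\le\eta.
\end{equation}

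For those $r$ with $[s_r,t_r]$ containing the slab, let $V_{r,a}$ be the supremum of the scores of $r$-chains with $z(j\Delta)\in E_a$, computed with $-Q$ in this slab. Call $E_a$ \emph{competitive} for $r$ if $V_{r,a}\ge\max_bV_{r,b}-2\delta^{1/4}$. On \eqref{E.slab}, only chains through competitive arcs matter for either content.

The variables $V_{r,a}-\Delta^2\xi_{j,a}$ do not depend on $\xi_{j,\cdot}$. Hence six given arcs are all competitive for $r$ with probability at most $(4\delta^{1/4}/\Delta^2)^5=o(\delta)$. Outside these events at most $5m$ arcs are competitive for some $r$, so three consecutive arcs $E_{a-1},E_a,E_{a+1}$ are competitive for none. A chain through a competitive arc then avoids $E_a$ throughout block $j$. So the suprema depend on the slab only through its restriction to $\{(x,y)\in J_a^2:|x-y|\le\eta\}$. Since $a$ can be chosen as a function of the remaining data, (P3) completes the proof.
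\end{proof}

\subsection{A convergence criterion}\label{S.crit}

A \emph{curve} is a continuous map $[0,1]\to\R\times I$ with nondecreasing time coordinate. A \emph{weight} is a function $w$ from curves to $[-\infty,\infty)$ that is additive under concatenation. Its \emph{passage function} $d(x,s;y,t)$ is the supremum of $w$ over curves from $(x,s)$ to $(y,t)$.

\begin{definition}
Random weights $w_N$, defined on time intervals that exhaust $I$, form a \emph{scheme for $\rho$} if the following hold.
\begin{enumerate}
\item[(S1)] $w_N(\pi+(1,0))=\lambda_Nw_N(\pi)$ for constants $\lambda_N\to1$.
\item[(S2)] The weights of curves in disjoint closed time intervals are independent.
\item[(S3)] For each open interval $J$ of length less than $1$, there are weights $w_N^J$ that agree with $w_N$ on curves in $J\times I$ and whose passage functions satisfy $d_N^J\Rightarrow\cK^\rho$.
\end{enumerate}
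\end{definition}

\begin{proposition}\label{P.crit}
The passage functions $d_N$ of a scheme for $\rho$ converge in law to a landscape of circumference $\rho$.
\end{proposition}

\begin{proof}
By Proposition~\ref{P.uniq} we may pass to subsequences. By Skorokhod representation, assume that almost surely $d_N^J\to\cK^J$ for all $J$ with rational endpoints, where each $\cK^J$ is a copy of $\cK^\rho$.

Fix $[a,b]\subset I$ and a finite family $\mathcal J$ of such intervals that contains $(-\frac25,\frac25)$ and $(\frac1{10},\frac9{10})$. Every interval of length at most $\frac14$ has an integer translate inside one of these two. Put $\kappa=\rho(a)^2$ and $\sM=1+2\sup|\cK^J+Q|$, with the supremum over $J\in\mathcal J$, $x,y\in J$ and $a\le s<t\le b+1$. Since $d_N^J(x,s;y,t)\le d_N^J(x,s;y,t+\ep)-d_N^J(y,t;y,t+\ep)$, there are $\ep_N\downarrow0$ such that for large $N$,
\begin{equation}\label{E.up}
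d_N^J(x,s;y,t)\le\sM-\frac{\kappa(y-x)^2}{t-s+\ep_N}\qquad(x,y\in J\in\mathcal J,\ a\le s\le t\le b).
\end{equation}
All curves below lie in $\R\times[a,b]$.

\step1 We show that curves which move much are light. Fix $\eta\le\frac18$. Follow a curve backward from its endpoint $(y,t)$, and cut it whenever it is at spatial distance $\eta$ from the previous cut. This produces $\ell$ \emph{crossings}, of durations $\tau_1,\dots,\tau_\ell$, and a remainder. By (S1) and \eqref{E.up}, for fixed $L$, large $N$ and $\ell\le2L$,
\begin{equation}\label{E.cross}
w_N(\pi)\le\lambda_N^{\lfloor y\rfloor}\Bigl[2(\ell+1)\sM-\sum_{i=1}^\ell\frac{\kappa\eta^2}{2(\tau_i+\ep_N)}\Bigr].
\end{equation}
The sum is at least $\kappa\eta^2\ell^2/(2(b-a+1))$. So for large $L$ the bracket is at most $-L$ whenever $L\le\ell\le2L$. A curve with at least $L$ crossings is a concatenation of such curves. Hence it has weight at most $-L/2$ if it ends in a given compact set and $N$ is large. Together with \eqref{E.cross}, this gives the following, uniformly in large $N$.
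\begin{enumerate}
\item[(A)] The weights of curves ending in a given compact set are bounded above. Among these curves, those whose weight exceeds a given constant have boundedly many crossings, with durations bounded away from $0$.
\end{enumerate}
As $\eta$ is arbitrary, the latter curves are uniformly bounded and asymptotically equicontinuous in time.

\step2 We show that short passage times are local. There is a deterministic $c=c(\rho,a,b,\eta)\in(0,\eta)$ with the following property.
\begin{enumerate}
\item[(B)] If $[y-\eta,y+\eta]\subset J\in\mathcal J$, $|x-y|\le c$ and $\delta:=t-s\le c/\sM$, then $d_N(x,s;y,t)=d_N^J(x,s;y,t)$ for large $N$, uniformly for $\delta$ bounded away from $0$.
\end{enumerate}
Indeed, let $c$ be small and consider a curve from $(x,s)$ to $(y,t)$ that reaches distance $\eta$ from $y$. Its $w_N$-weight is at most $-\kappa\eta^2/(4\delta)$, by the argument of Step 1 with $L=1$. The same holds for its $w_N^J$-weight, by cutting at its last visit to $y\pm\eta$ and using \eqref{E.up} twice. On the other hand $d_N^J\ge-Q-\sM>-\kappa\eta^2/(8\delta)$. So both suprema may be restricted to curves within $\eta$ of $y$, where the two weights agree.

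\step3 We conclude. By (B) and (S1), $d_N$ converges locally uniformly to a continuous limit on $\{|x-y|\le c,\ 0<t-s\le c/\sM\}$. Concatenating along straight lines shows that $d_N$ is bounded below on any compact set. By (A) there is then an $n$ such that, on this set and for large $N$,
\begin{equation}\label{E.chain}
d_N(x,s;y,t)=\sup\sum_{i=1}^nd_N(z_{i-1},r_{i-1};z_i,r_i).
\end{equation}
Here the $r_i$ divide $[s,t]$ into equal parts of length at most $c/\sM$, and $z_0=x$, $z_n=y$, $|z_i-z_{i-1}|\le c$. Hence $d_N$ converges locally uniformly to a continuous function $\cP$.

Periodicity, the reverse triangle inequality and (P2) pass to the limit. By (A), nearly optimal curves converge along a subsequence to the graph of a path. Cutting them at the times of any partition shows that this path is a geodesic. Finally, given a compact interval of length less than $1$, choose $\eta$ and $J\in\mathcal J$ so that $J$ contains its closed $\eta$-neighborhood. Then (B) gives (P3), because $\P(\sM>c/\delta)=o(\delta)$ by Proposition~\ref{P.full}(i).
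\end{proof}

\section{Discounted last passage percolation}\label{S.disc}

This section contains the exact results. We use the following standard facts about the Pitman transform, for discrete or continuous lines; see \cite[Section 3]{DNV22} and \cite{BBO05}. The transform preserves all multi-point passage times across the two lines on which it acts. Applying it to $m$ lines along any reduced word of the longest permutation gives their \emph{melon} $W$. The melon is ordered, $W_1+\dots+W_k$ is the passage time of $k$ disjoint paths, and each $W_k$ increases when a line is added. For summable discrete lines these facts follow from the finite case by truncation.

\subsection{The Pitman transform of self-similar lines}

A \emph{line} is a sequence $w:\Z\to[0,\infty)$ with $w_{c+n}=qw_c$. We identify it with $(w_1,\dots,w_n)$ and write $\bar w(c)=\sum_{c'\ge c}w_{c'}$. A pair $(w,v)$ is \emph{ordered} if $\bar w(c+1)\ge\bar v(c)$ for all $c$, and \emph{strictly ordered} if these inequalities are strict. The Pitman transform $(w,v)\mapsto(v',\tilde w)$ is defined by
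$$\bar v'(c)=w_c+\max\{\bar v'(c+1),\bar v(c)\},\qquad \bar v'(\infty)=0,\qquad\tilde w=w+v-v'.$$
With $J_c=\bar v'(c)-\bar v(c)$, this reads
\begin{equation}\label{E.local}
\tilde w_c=\min(v_c,J_{c+1}),\qquad v'_c=w_c+(v_c-J_{c+1})_+,\qquad J_c=w_c+(J_{c+1}-v_c)_+ .
\end{equation}
The map $(w_c,v_c,J_{c+1})\mapsto(\tilde w_c,v_c',J_c)$ is a piecewise linear involution with determinant $\pm1$.

\begin{lemma}\label{L.two}
The Pitman transform is the identity on ordered pairs. It maps the remaining pairs bijectively onto the strictly ordered pairs and multiplies their Lebesgue measure by $q$. The inverse of this bijection is determined by
\begin{equation}\label{E.inv}
\bar v(c+1)=\min_{c'\le c}\bigl[\bar v'(c'+1)-\tilde w_{c'}-\dots-\tilde w_c\bigr].
\end{equation}
\end{lemma}

\begin{proof}
The pair is ordered if and only if $J_{c+1}\ge v_c$ for all $c$, and then $v'=w$ and $\tilde w=v$. Suppose it is not ordered. Put $D(c)=\sum_{c'\ge c}(v_{c'}-\tilde w_{c'})$ and $g(c)=\bar v'(c+1)-\sum_{c'\ge c}\tilde w_{c'}$. Then $D>0$, and $D(c)\to\infty$ as $c\to-\infty$. The first equation in \eqref{E.local} says that $D(c+1)=\min\{g(c),D(c)\}$. Hence $D(c+1)=\min_{c'\le c}g(c')$, which is \eqref{E.inv}. It also shows that $g>0$, so the image is strictly ordered.

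Conversely, let $(v',\tilde w)$ be strictly ordered. Define $\bar v$ by \eqref{E.inv}, and put $J_c=\bar v'(c)-\bar v(c)\ge0$ and $w_c=\min(v'_c,J_c)$. The recursion $\bar v(c+1)=\min\{\bar v'(c+1),\bar v(c)\}-\tilde w_c$ says that the involution sends $(\tilde w_c,v'_c,J_c)$ to $(w_c,v_c,J_{c+1})$. So $(w,v)$ is a preimage, and it is not ordered because $D>0$.

For the Jacobian, compose the involutions for $c=n,\dots,1$ to get a map $\Theta:(w,v,J_{n+1})\mapsto(\tilde w,v',J_1)$ of determinant $\pm1$. Near almost every unordered pair $\Theta$ is linear, and $J_c-v'_c=J_{c+1}-v_c<0$ for some $c$. So $J_1$ does not depend on $J_{n+1}$ under $\Theta$, and $J_{n+1}$ does not depend on $J_1$ under $\Theta^{-1}$. The first fact gives $\Theta=\bigl(\begin{smallmatrix}A&b\\e^T&0\end{smallmatrix}\bigr)$, and the second gives $\det A=0$. Imposing $J_{n+1}=qJ_1$, the Pitman transform has matrix $A+qbe^T$. Its determinant is $q\,e^T\operatorname{adj}(A)b=-q\det\Theta$.
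\end{proof}

Given lines $w_1,\dots,w_{m+1}$, we \emph{insert} the last one as follows. Put $v_{m+1}=w_{m+1}$, and for $k=m,\dots,1$ let step $k$ transform $(w_k,v_{k+1})$ into $(v_k,\tilde w_k)$. Then $V_k(c):=\bar v_k(c)$ equals $w[(k,c)\to(m+1,\infty)]$. Call a step \emph{active} if its input is not ordered, and put $\tilde G_l(c)=\tilde w[(1,c)\to(l,\infty)]$.

\begin{lemma}\label{L.ins}
On the set where all steps are active, the map $(w_1,\dots,w_{m+1})\mapsto(v_1,\tilde w_1,\dots,\tilde w_m)$ is injective, preserves column sums and multiplies Lebesgue measure by $q^m$. Its image contains every tuple with $V_1(c+1)>\tilde G_m(c)$ for all $c$. Moreover, on this set,
\begin{equation}\label{E.dual}
G_l=V_1(1)-\min_{c\le0}\bigl[V_1(c+1)-\tilde G_l(c)\bigr],\qquad1\le l\le m.
\end{equation}
\end{lemma}

\begin{proof}
The first sentence follows from Lemma~\ref{L.two}. Iterating \eqref{E.inv} gives
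\begin{equation}\label{E.iter}
V_{k+1}(c+1)=\min_{c'\le c}\bigl[V_1(c'+1)-\tilde w[(1,c')\to(k,c)]\bigr].
\end{equation}
If $V_1(c+1)>\tilde G_m(c)$ for all $c$, then \eqref{E.iter} shows inductively that each $(v_k,\tilde w_k)$ is strictly ordered. So every step can be inverted.

For \eqref{E.dual}, put $J_{k,c}=V_k(c)-V_{k+1}(c)$, with $V_{m+2}=0$ and $\tilde w_{m+1}=0$. Then
$$\sum_{i\ge k}J_{i,c}=\max_{j\ge k}\Bigl[\sum_{i=k}^jw_{i,c}+\sum_{i\ge j}J_{i,c+1}\Bigr],\qquad w_{k,c}+J_{k,c+1}=J_{k,c}+\tilde w_{k,c}.$$
Thus the pair of \emph{columns} $(J_{\cdot,c},\tilde w_{\cdot,c})$ is the Pitman transform of $(w_{\cdot,c},J_{\cdot,c+1})$. Consequently the arrays $(w_{\cdot,1},\dots,w_{\cdot,C},J_{\cdot,C+1})$ and $(J_{\cdot,1},\tilde w_{\cdot,1},\dots,\tilde w_{\cdot,C})$ have the same passage times from first column to last. Letting $C\to\infty$ gives
$$G_l=\max_{k\le l}\bigl[V_1(1)-V_{k+1}(1)+\tilde w[(k,1)\to(l,\infty)]\bigr].$$
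Substituting \eqref{E.iter} with $c=0$ yields \eqref{E.dual}.
\end{proof}

\subsection{Proof of Theorem~\ref{T.finite}}

By continuity we may assume that the $a_i$ are distinct. For a function $F(a)$, set
$$\mathcal D_sF(a)=\sum_{i=1}^ne^{-(1-q)a_is}\prod_{j\ne i}\frac{a_j}{a_j-a_i}\,F(a_1,\dots,qa_i,\dots,a_n).$$
Let $E=\{G_k\le s_k\text{ for }k\le m\}$ and $\Pi=\prod_{k\le m}(1-q^{\nu_n(s_k)-k+1})$. We show that for $m\ge0$ and $s\ge s_m$, with $s_0=0$,
\begin{equation}\label{E.rec}
\E\bigl[\Pi\,q^{\nu_n(s)}\bigr]=\mathcal D_s\,\E[\Pi],\qquad\P(E,\,G_{m+1}>s)=q^{-m}\,\mathcal D_s\,\P(E).
\end{equation}
Then both sides of the theorem pass from $m$ to $m+1$ by the operator $1-q^{-m}\mathcal D_{s_{m+1}}$, and both equal $1$ for $m=0$.

\step1 We prove the first identity. By \cite[Sections 2.3 and 3.3]{BC14}, $\nu_n$ is the last coordinate of a Markov process on partitions $(\lambda_1,\dots,\lambda_n)$ started from $\emptyset$. Its transition probabilities over time $h$ are $e^{-h\sum a_i}Q_{\lambda/\mu}(h)P_\lambda(a)/P_\mu(a)$, where $P_\lambda$ is the $q$-Whittaker polynomial and $Q_{\lambda/\mu}(h)$ does not depend on $a$. So for bounded $g$,
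$$\E[\Pi\,g(\nu_n(s))]=e^{-s\sum a_i}\sum_\lambda c_\lambda\,g(\lambda_n)P_\lambda(a),$$
with $c_\lambda$ independent of $a$ and $g$. The claim follows from Macdonald's eigenrelation $\mathcal D_0P_\lambda=q^{\lambda_n}P_\lambda$ \cite[Section 2.2]{BC14}.

\step2 For $m=0$ the second identity is the formula for the tail of $(1-q)G_1=\sum_{c=1}^nw_{1,c}$. Let $m\ge1$. We show that there are coefficients $\kappa_i(a)$ with
\begin{equation}\label{E.expo}
\P(E,\,G_{m+1}>s)=\sum_{i=1}^n\kappa_i(a)\,e^{-(1-q)a_is}\qquad\text{for all }s\ge s_m.
\end{equation}
If step $k$ of the insertion is inactive, then $G_{m+1}=G_k$. So all steps are active on our event. By \eqref{E.dual}, its image is described by
$$V_1(1)>s,\qquad V_1(c+1)-\tilde G_l(c)\ge V_1(1)-s_l\quad(l\le m,\ c\le0).$$
Here $V_1(1)-s_l>0$, and $V_1(c+1)-\tilde G_l(c)$ is multiplied by $q^{-1}$ when $c$ decreases by $n$. So it suffices to impose the conditions for $-n<c\le0$, and by Lemma~\ref{L.ins} every tuple that satisfies them is in the image. The density of the weights depends only on column sums. Hence our probability is $q^{-m}$ times the probability of these conditions for independent lines $v_1,\tilde w_1,\dots,\tilde w_m$ with the original law.

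The walk $S_j=V_1(1-j)-V_1(1)$, $0\le j\le n$, has independent exponential steps of rates $qa_n,\dots,qa_1$, and $S_n=(q^{-1}-1)V_1(1)$. The conditions become
$$S_n>(q^{-1}-1)s,\qquad S_j\ge b_j:=\max_{l\le m}\bigl(\tilde G_l(-j)-s_l\bigr)\quad(0\le j<n).$$
The case $j=0$ forces $\tilde G_l(0)\le s_l$. Then $\tilde G_l(-j)\le q^{-1}s_l$, and so $b_j\le h:=(q^{-1}-1)s_m$. Condition on $\tilde w$ and stop the walk when it first exceeds $h$. From then on the barrier is irrelevant, and the overshoot is exponential. So given the past, $S_n-h$ is a sum of independent exponential variables with distinct rates among the $qa_i$. This proves \eqref{E.expo}.

\step3 We compute the coefficients. Suppose that $a_1$ is the smallest rate, and let $s\to\infty$. On $E$, a path that avoids $(m+1,1)$ has weight at most $s_m+\bar w_{m+1}(2)$. This exceeds $s$ with probability $o(e^{-(1-q)a_1s})$. The best path through $(m+1,1)$ has weight $\sum_{k\le m}w_{k,1}+(1-q)^{-1}\sum_{c=1}^nw_{m+1,c}$, and the first sum is at most $s_m$ on $E$. Therefore
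$$\kappa_1(a)=\prod_{j\ne1}\frac{a_j}{a_j-a_1}\,\E\bigl[\mathbf 1_E\,e^{(1-q)a_1\sum_{k\le m}w_{k,1}}\bigr]=q^{-m}\prod_{j\ne1}\frac{a_j}{a_j-a_1}\,\P_{(qa_1,a_2,\dots,a_n)}(E).$$

The left side of \eqref{E.expo} is holomorphic on $\{\operatorname{Re}a_i>0\}$. Solving \eqref{E.expo} at $s=s_m,\dots,s_m+n-1$ shows that $\kappa_1$ is meromorphic there. So the last expression equals $\kappa_1(a)$ for all distinct rates.

Finally, the $G_k$ are functions of the one-period passage times $w[(k,1)\to(l,n)]$, $k\le l$. Their joint law is invariant under permutations of the column rates \cite[Theorem 3.1]{BEMSS25}. This gives the other $\kappa_i$, and proves \eqref{E.rec}. \qed

\subsection{Self-similar Brownian lines}

Write $q=e^{-\beta}$ and $\gamma=\frac{1-q}{1+q}$. A \emph{self-similar Brownian motion} is the continuous process $B$ on $[0,\infty)$ that satisfies $B(q^2u)=qB(u)$ and has standard Brownian increments on $[q^2,1]$. It then has Brownian increments on every interval $[q^2u,u]$.

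The process $X(\sigma)=e^{-\sigma}B(e^{2\sigma})$ is $\beta$-periodic, and over one period it solves $dX=-X\,d\sigma+\sqrt2\,d\mathsf W$ for a Brownian motion $\mathsf W$. Since $X(\beta)-qX(0)=(1-q)X(0)$ is a functional of $\mathsf W$, the density of $X(0)$ at $x$ is proportional to the return density from $x$ to $x$. Given $X(0)$, the path is a bridge. So $X$ is the stationary \emph{Ornstein--Uhlenbeck loop}. In particular $B$ obeys Brownian scaling in law. The covariance of $X$ at distance $h\le\beta$ is $\cosh(\beta/2-h)/\sinh(\beta/2)$, so $\E(X(h)-X(0))^2\le2h$.

Take all $a_c=1$ and let $n\to\infty$ with $q$ fixed. By Donsker's theorem, the processes $\sqrt{(1-q^2)/n}\,(\bar w_k-\E\bar w_k)$ converge to independent self-similar Brownian motions $B_k$, with column $1+jn$ corresponding to $u=q^{2j}$. A lattice path across finitely many lines visits every column once, apart from boundedly many extra sites. So passage times and melons converge too. In particular, jointly in $k$,
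\begin{equation}\label{E.donsker}
n^{-1/2}\bigl((1-q)G_k-n\bigr)\Rightarrow\sqrt\gamma\,B[(0,k)\to(1,1)].
\end{equation}

\begin{proposition}\label{P.melon}
The melon of $m$ independent self-similar Brownian motions has the law of $m$ such motions conditioned to be ordered.
\end{proposition}

\begin{proof}
For loops, the ordering event has positive probability. Its boundary is null, because constants are Cameron--Martin shifts. So it suffices to prove the statement for exponential lines.

The melon of $m+1$ lines is obtained by inserting the last line into the melon of the others. By induction, it is enough to show that insertion pushes Lebesgue measure on $\{w_1,\dots,w_m\text{ ordered}\}$ to a multiple of Lebesgue measure on ordered $(m+1)$-tuples.

On this domain, once a step is inactive, so are all later ones. Thus the domain splits into pieces indexed by $r\in\{1,\dots,m+1\}$, on which exactly the steps $m,\dots,r$ are active. On each piece insertion is injective with Jacobian $q^{m+1-r}$. It remains to see that each piece covers all strictly ordered tuples.

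Given such a tuple, Lemma~\ref{L.ins} applied to its lines $r,\dots,m+1$ inverts the steps $r,\dots,m$. The lines $\tilde w_k$ are ordered. So \eqref{E.dual}, with any starting point $(k,c)$, $k\ge r$, in place of $(1,1)$, shows that $w[(k,c)\to(l,\infty)]$ does not depend on $l\in\{k,\dots,m\}$. This means that $w_r,\dots,w_m$ are ordered. The pair $(w_{r-1},w_r)$ is ordered because $(w_{r-1},v_r)$ is and $\bar w_r\le V_r$.
\end{proof}

\section{Two scaling limits}\label{S.lim}

From now on the $B_i$, $i\in\Z$, are independent self-similar Brownian motions with $q=e^{-\beta}$ and $\beta=N^{-1/3}$. We find the limit of their passage times from the axis, first as the terminal point varies and then as the initial line varies.

\subsection{The periodic Airy limit}

Let $X_1\ge\dots\ge X_m$ be the loops associated with the melon of $m$ lines. The one-point case of the next statement is in \cite{LW20}, and the limiting kernel was found in \cite{LMS17}. The use of log-concavity for tightness follows \cite{Wu24}.

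\begin{proposition}\label{P.airy}
If $m/N\to R^3>0$, then $\bigl(m^{1/6}(X_k(\beta z)-2\sqrt m)\bigr)_{k,z}\Rightarrow\bigl(\Ap_k(Rz)\bigr)_{k,z}$. Moreover, $\E\osc\Ap_k\le C\sqrt R$ for a universal constant $C$.
\end{proposition}

\begin{proof}
By Proposition~\ref{P.melon}, the loops are Gaussian conditioned on a convex set. Harg\'e's inequality \cite{Har04} states that such conditioning, followed by recentering, decreases the expectation of every convex function. The increments of $X_k$ are centered, by rotation invariance. So, conditioning at finitely many times and taking a limit, $\E(X_k(\sigma+h)-X_k(\sigma))^4\le12h^2$. Kolmogorov's criterion gives equicontinuity and the oscillation bound. It remains to find the finite-dimensional limit.

Let $\varphi_j$ be the orthonormal Hermite functions for the weight $e^{-x^2/2}$. Replace $m$ by a sum of independent Bernoulli variables of means $f_0(\beta(\mu-j))$, $j\ge0$. In this grand canonical ensemble, the non-intersecting loops at times $\beta z$, $z\in(-\frac12,\frac12]$, are determinantal with kernel
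$$\sum_{j\ge0}f_{z'-z}\bigl(\beta(\mu-j)\bigr)\varphi_j(x)\varphi_j(x');$$
see \cite{LMS17} and \cite[Section 1.4]{LW20}. Take $\mu=m\pm m^{1/4}$ and put $v=(m-j)m^{-1/3}$. By the Plancherel--Rotach asymptotics \cite[Chapter 11]{Olv97}, the function $m^{1/12}\varphi_j(2\sqrt m+m^{-1/6}x)$ is $\Ai(x+v)+o(1)$ locally uniformly. For $x$ bounded below, it is at most $Ce^{-c(x+v)_+}$ in absolute value. Also $|f_h|\le1$, and $f_h$ decays exponentially at $-\infty$.

The rescaled kernel is therefore a Riemann sum that converges locally uniformly to \eqref{E.kernel}, and on the diagonal it is at most $Ce^{-cx}$ for $x\ge0$. So the point processes converge and no particle escapes to $+\infty$. Hence the ordered particles converge to those of $\Ap$; see \cite[Section 2]{Dim26}.

The random number of lines has mean $\mu+O(1)$ and variance $O(m^{1/3})$. With probability tending to $1$, it exceeds $m$ for one sign and is less than $m$ for the other. Melon curves increase with the number of lines, so the same limit holds for $m$ lines.
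\end{proof}

\subsection{The KPZ limit}

\begin{proposition}\label{P.kpz}
Fix $t>0$ and $x_1<\dots<x_p$, and let $m_i=t\beta^{-3}+2x_i\beta^{-2}+O(1)$. Then
$$\bigl(\beta^{-1/2}B[(0,m_i)\to(t,1)]-2t\beta^{-2}-2x_i\beta^{-1}\bigr)_{i\le p}\Rightarrow\bigl(\log\cZ(2t,2x_i)+t/12+g_i\bigr)_{i\le p},$$
where the $g_i$ are standard Gumbel variables, independent of each other and of $\cZ$.
\end{proposition}

The field $U$ in the proof is analogous to the Hopf--Cole transform of the point-interacting Brownian motions of \cite{SS15}; see also \cite{BBR26}. Step 3 adapts the duality method of \cite{Myt98}.

\begin{proof}
\step1 We take the diffusive limit of $q$-TASEP with $q$ fixed and $a_c=1$. Put $Z_c(\tau)=q^{\nu_c(\tau/(1-q))}$ for $c\ge1$ and $Z_c=0$ for $c\le0$, and write $\nabla Z_c=Z_c-Z_{c-1}$. Then $Z_c$ has drift $-\nabla Z_c$, so $\E Z_c(\tau)=\P(\mathrm{Poisson}(\tau)<c)$. The martingale parts are orthogonal, and their brackets grow at rate
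$$(1-q)Z_c\nabla Z_c=\gamma\bigl(\nabla(Z^2)_c+e_c\bigr),\qquad e_c=(qZ_c-Z_{c-1})\nabla Z_c\ge0.$$
The drift of $\sum_c(Z_c-Z_c^2)$ is $\sum_ce_c$. Hence
\begin{equation}\label{E.excess}
\E\int_0^\tau\sum_ce_c\le\sum_c\E Z_c(\tau)\bigl(1-\E Z_c(\tau)\bigr)=O(\sqrt\tau).
\end{equation}

The field $U^n(r,y)=Z_{\lfloor nr-\sqrt ny\rfloor}(nr)$ is nonincreasing in $y$ with values in $[0,1]$, so it lives in a compact subset of $L^1_{\rm loc}$. For $\phi\in C_c^\infty$, consider $n^{-1/2}\sum_cZ_c(nr)\phi((nr-c)/\sqrt n)$. Its jumps are $O(n^{-1/2})$, its bracket grows at a bounded rate, and summation by parts shows that its drift is $\frac12\langle U^n,\phi''\rangle+O(n^{-1/2})$. So $U^n$ has a subsequential limit $U$, continuous in $r$, with $U(0,y)=\mathbf 1_{y<0}$. By \eqref{E.excess}, $\langle U_r,\phi\rangle-\frac12\int_0^r\langle U,\phi''\rangle$ is a continuous martingale whose bracket grows at rate $\gamma\langle U^2,(\phi^2)'\rangle$.

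For $T>0$, the function $U(T,\cdot)$ is monotone with continuous mean, so it is almost surely continuous at each given point. Apply Theorem~\ref{T.finite} with $\lfloor nT\rfloor$ columns and $(1-q)s_k=nT+\sqrt ny_k$. By \eqref{E.donsker} and scaling, for $T=2t$ and $y_1\le\dots\le y_m$,
\begin{equation}\label{E.BU}
\P\bigl(\sqrt{2\gamma}\,B[(0,k)\to(t,1)]\le y_k\text{ for }k\le m\bigr)=\E\prod_{k=1}^m\bigl(1-q^{1-k}U(T,y_k)\bigr).
\end{equation}
The product lies in $[0,1]$. Indeed, $U$ takes values in $\{0,1,q,q^2,\dots\}$ and is nonincreasing, so a negative factor is always preceded by a zero factor.

\step2 We tilt $U$ and estimate second moments. Let $\theta=1/(2\gamma)$, with $q$ close enough to $1$ that $\theta\ge2$, and put
$$\tilde U(r,x)=\theta e^{\theta x+\theta^2r/2}\,U(r,\theta r+x).$$
This field solves the same martingale problem, with bracket rate $\langle\tilde U^2,\phi^2+\gamma(\phi^2)'\rangle$. It starts from $\theta e^{\theta x}\mathbf 1_{x<0}$, and $\E\int\tilde U(r,x)dx=1$.

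The moment formula of \cite[Section 2]{BCS14}, with its contours opened to vertical lines $0<\operatorname{Re}z_1<q\operatorname{Re}z_2<q$, states that for $c_1\ge c_2\ge1$,
$$\E[Z_{c_1}(\tau)Z_{c_2}(\tau)]=q\iint\frac{z_1-z_2}{z_1-qz_2}\prod_{j=1}^2\frac{e^{-\tau z_j}}{(1-z_j)^{c_j}}\frac{dz_j}{2\pi\im z_j}.$$
Substitute $z_j=(\theta+\zeta_j)/\sqrt n$ and let $n\to\infty$. For $x\le x'$, with $\operatorname{Re}\zeta_1=-1$ and $\operatorname{Re}\zeta_2=1$, we obtain
\begin{equation}\label{E.second}
\E[\tilde U(r,x)\tilde U(r,x')]=q\iint\frac{(\zeta_1-\zeta_2)\,e^{-x\zeta_1-x'\zeta_2}}{\zeta_1-q\zeta_2+(1+q)/2}\prod_{j=1}^2\frac{e^{r\zeta_j^2/2}\,d\zeta_j}{2\pi\im(1+2\gamma\zeta_j)}.
\end{equation}
In particular, $x\mapsto\tilde U(T,x)$ is continuous in $L^2(\P)$, locally uniformly in $x$ and uniformly as $q\uparrow1$. Setting $x'=x+h$ and integrating over $x$ gives
$$\E\int\tilde U(r,x)\tilde U(r,x+h)\,dx=\frac{2q}{1+q}\int_{1+\im\R}\frac{\zeta}{\zeta-1/2}\,\frac{e^{r\zeta^2-|h|\zeta}}{1-4\gamma^2\zeta^2}\,\frac{d\zeta}{2\pi\im}.$$
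Let $\chi$ be a smooth even probability density supported in $[-\delta,\delta]$, $\delta\le1$. For $r\le T$, the last formula gives, uniformly as $q\uparrow1$,
\begin{equation}\label{E.L2}
\E\|\tilde U_r\|_2^2\le Cr^{-1/2},\qquad\E\|\tilde U_r-\chi*\tilde U_r\|_2^2\le C\min(r^{-1/2},\delta/r).
\end{equation}

\step3 We show that $\tilde U(T,\cdot)$ converges to $\cZ(T,\cdot)$ as $q\uparrow1$. Let $Y$ be an independent solution of the stochastic heat equation started from $\phi\in C_c^\infty$, $\phi\ge0$. On $[0,T]\times\R$ it is bounded in $L^2(\P)$ and uniformly $L^2(\P)$-continuous in $x$. Put $F(r,r')=\E\exp(-\langle\tilde U_r,\chi*Y_{r'}\rangle)$.

Apply It\^o's formula in each variable; \eqref{E.L2} permits these test functions. The two Laplacian terms are equal. Thus, by \cite[Lemma 4.4.10]{EK86},
$$|F(T,0)-F(0,T)|\le\frac12\int_0^T\E\bigl|\langle\tilde U_r^2,\psi^2+\gamma(\psi^2)'\rangle-\langle(\chi*\tilde U_r)^2,Y_{T-r}^2\rangle\bigr|\,dr,\qquad\psi=\chi*Y_{T-r}.$$
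By independence and \eqref{E.L2}, the integrand is at most
$$Cr^{-1/2}\Bigl(\sup_x\E|\psi^2-Y_{T-r}^2|+\gamma\sup_x\E|(\psi^2)'|\Bigr)+Cr^{-1/4}\min(r^{-1/2},\delta/r)^{1/2}.$$
So the integral vanishes as $q\uparrow1$ and then $\delta\downarrow0$. In the same limit $F(0,T)\to\E e^{-Y_T(0)}$, which equals $\E e^{-\langle\cZ_T,\phi\rangle}$ by time reversal. Also $F(T,0)$ is within $\|\chi*\phi-\phi\|_\infty$ of $\E e^{-\langle\tilde U_T,\phi\rangle}$.

Thus the Laplace functionals of $\tilde U_T$ converge to those of $\cZ_T$. By the continuity noted after \eqref{E.second}, $(\tilde U(T,2x_i+o(1)))_i\Rightarrow(\cZ(T,2x_i))_i$.

\step4 Fix $h_1,\dots,h_p\in\R$ and put $\hat y_i=\sqrt{2\gamma\beta}\,(h_i+2t\beta^{-2}+2x_i\beta^{-1})$. Use \eqref{E.BU} with $y_k=\hat y_i$ for $m_{i-1}<k\le m_i$, where $m_0=0$. Passage times increase with $k$, so the left side is the joint distribution function at $(h_i)$ that we want.

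Since $2\gamma=\beta-\beta^3/12+O(\beta^5)$ and $T=2t$, we have $\hat y_i-\theta T=2x_i+o(1)$ and
$$\theta\hat y_i-\theta^2T/2=t\beta^{-2}+2x_i\beta^{-1}+h_i-t/12+o(1).$$
Therefore, jointly in $i$,
$$\omega_i:=\frac{q^{1-m_i}U(T,\hat y_i)}{1-q}=e^{t/12-h_i+o(1)}\,\tilde U(T,2x_i+o(1))\Rightarrow e^{t/12-h_i}\cZ(2t,2x_i).$$
The product in \eqref{E.BU} is $\prod_i\prod_{0\le l<m_i-m_{i-1}}(1-(1-q)q^l\omega_i)$, and $q^{m_i-m_{i-1}}\to0$. By bounded convergence, its mean tends to $\E\exp(-\sum_ie^{t/12-h_i}\cZ(2t,2x_i))$. This is the distribution function of the claimed limit.
\end{proof}

\section{The landscape on the cone}\label{S.proofs}

We now show that self-similar Brownian LPP converges to the landscape on the cone, and then carry the limits of Section~\ref{S.lim} through the apex.

\subsection{Proof of Theorem~\ref{T.land}}

Uniqueness is Proposition~\ref{P.uniq}. For $t>0$, associate with $(x,t)$ the horizontal coordinate $u=te^{2\beta x}$. Call a curve admissible if $u$ is nondecreasing along it and increases only on lines, that is, at times in $N^{-1}\Z$. For an admissible curve from $(x,s)$ to $(y,t)$, set
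$$w_N(\pi)=\beta^{-1/2}\cdot(\text{total increment of $B$ along }\pi)-2\beta^{-2}\bigl(te^{\beta y}-se^{\beta x}\bigr),$$
and give all other curves weight $-\infty$. Then (S1) holds with $\lambda_N=e^\beta$, and (S2) is clear.

If $J$ has length less than $1$, the line at time $t$ has Brownian increments on $te^{2\beta J}$. Extend these independently to true Brownian motions, and use the extensions to define $w_N^J$. We have $te^{2\beta y}=t+2\beta(ty+o(1))$. At such a point the centerings in \eqref{E.LN} and in $w_N$ differ by $\beta^{-2}t(e^{\beta y}-1)^2\to ty^2$. Thus Proposition~\ref{P.full}(ii) gives (S3) for $\rho(t)=t$, and $d_N\Rightarrow\cC$ by Proposition~\ref{P.crit}.

By the scaling invariance of $\cL$, the function $c^{-1}\cP^\rho(x,t_0+c^3s;y,t_0+c^3t)$ is a landscape of circumference $c^{-2}\rho(t_0+c^3t)$, and schemes transform in the same way. This gives existence whenever $\rho_1>0$. It also shows that the rescaled $\cC$ in the theorem has circumference $\rho_\ep(t)=1+\sqrt\ep\,t$, and clearly $\cK^{\rho_\ep}\Rightarrow\cK^1$. Along any sequence $\ep\downarrow0$, let $N(\ep)$ grow fast enough. Then the rescaled weights $w_{N(\ep)}$ form a scheme for $\rho\equiv1$, and their passage functions are asymptotically equal in law to $\cP^{\rho_\ep}$. Proposition~\ref{P.crit} gives the existence of $\cP^1$ and the convergence $\cP^{\rho_\ep}\Rightarrow\cP^1$. Other constant $\rho$ follow by scaling.

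Finally, consider periodic exponential LPP at half filling, scaled to period $1$. Give a monotone curve the centered weight of the lattice points it visits, its endpoint excluded. This is a scheme for $\rho\equiv1$, because exponential LPP in the plane converges to $\cL$ \cite{DV21}. Its passage times on the cylinder are $\max_jd_N(x+j,s;y,t)$, and by (A) they converge to $\max_j\cP^1(x+j,s;y,t)$. By \cite[Theorem C]{ACS26}, they also converge to the periodic directed landscape. \qed

\subsection{Disjoint paths}

In the Brownian scheme, let $d_N(\bx,s;\by,t)$ be the largest total weight of $k$ ordered curves that share no segment of a line. These values satisfy the composition law at any time that carries no line. We perturb cutting times by $o(1/N)$ to ensure this.

\begin{lemma}\label{L.multi}
Jointly for all $k$, $d_N(\bx,s;\by,t)\Rightarrow\cC(\bx,s;\by,t)$, and the limit is continuous. Equivalently, $\cL_N\Rightarrow\Lc$ for self-similar lines.
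\end{lemma}

\begin{proof}
We use the notation of the proof of Proposition~\ref{P.crit}. By Proposition~\ref{P.full}(ii), we may assume that the multi-point values of each $d_N^J$ converge to those of $\cK^J$. By Proposition~\ref{P.full}(iii), we may enlarge $\sM$ so that these limits are at least $-\sum_iQ(x_i,s;y_i,t)-\sM$ for up to $k$ paths.

Take $\eta=1/(20k)$. Split the indices into \emph{clusters} by cutting wherever $y_{i+1}-y_i>3\eta$. The $\eta$-neighborhoods of the clusters are disjoint, and each has an integer translate inside some $J\in\mathcal J$.

Suppose that $|x_i-y_i|\le c$ for all $i$ and $\delta=t-s\le c/\sM$, where $c$ is small depending on $k$. As in the proof of (B), a curve that reaches distance $\eta$ from its endpoint has weight at most $-\kappa\eta^2/(4\delta)$, and any other curve has weight at most $2\sM$. So for each cluster, the optimizers for $d_N^J$ and for $\cK^J$ stay within $\eta$ of their endpoints. The former combine into an admissible tuple for $w_N$, so the optimizers for $w_N$ are localized in the same way.

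Hence $d_N(\bx,s;\by,t)$ converges to the sum of the $\cK^J$-values of the clusters. By (B), lengths in $\cC$ and in $\cK^J$ agree for paths inside $J$. So this sum is the largest total $\cC$-length of a tuple as in \eqref{E.multi} whose paths stay within $\eta$ of their endpoints.

For general endpoints, (A) gives the analogue of \eqref{E.chain} for tuples. So $d_N$ converges locally uniformly to a continuous limit. Concatenating optimizers for the short intervals creates only finitely many meeting times, so the limit is at most $\cC(\bx,s;\by,t)$. Conversely, cut any tuple in \eqref{E.multi} into intervals of length at most $c/\sM$ on which every path oscillates by at most $c$. The previous paragraph shows that its total length is at most the limit.
\end{proof}

For $x\in\R$, let $j=\lfloor2x\beta^{-2}\rfloor$ and $B^x_i=B_{i+j}$. By \eqref{E.LN}, the rescaled passage function of $B^x$ is
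\begin{equation}\label{E.shift}
\cL_N\bigl(\bx+j\beta^2/2,\,s-j/N;\ \by+j\beta^2/2,\,t-j/N\bigr).
\end{equation}
It converges, jointly with $\cL_N$, to $\Lc(\bx+x,s;\by+x,t)$. In particular, the law of $\Lc$ is invariant under spatial translations.

\subsection{Proofs of Theorems~\ref{T.sheet}, \ref{T.airy} and~\ref{T.kpz}}

\step1 We split the melon at time $\ep$. Let $W$ be the melon of the lines with times in $[0,t]$, and put
$$H^t_i(z)=\beta^{-1/2}W_i(te^{2\beta z})-2\beta^{-2}te^{\beta z}.$$
The functions $e^{-\beta z}H_i^t(z)$ are $1$-periodic. By Proposition~\ref{P.airy}, they converge in law to
\begin{equation}\label{E.A}
A^t_i(z)=R\,\Ap_i(Rz),\quad R=t^{1/3},\qquad\text{and}\qquad\E\osc A_i^t\le C\sqrt t.
\end{equation}
For $\ep<t$, the composition law gives
\begin{equation}\label{E.comp}
\sum_{i\le k}H^t_i(y)=\max_\bz\bigl[F(\bz)+d_N(\bz,\ep;y^k,t)\bigr],
\end{equation}
where $F(\bz)$ is the centered $k$-path passage time from the origin to $(\bz,\ep)$.

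We compute $F$ across the melon at time $\ep$. A path there collects the value of the top curve at its endpoint, minus the gaps between consecutive curves at its jumps. Gaps are nonnegative and vanish at the origin, so the $l$-th path may jump to curve $l$ at once. By disjointness, its remaining jumps occur in $[z_1,z_k]$. Hence, for some $z_{il}\in[z_1,z_k]$,
\begin{equation}\label{E.F}
F(\bz)=\sum_{l\le k}H^\ep_1(z_l)-\sum_{i<l\le k}(H_i^\ep-H^\ep_{i+1})(z_{il}).
\end{equation}
This expression has $k^2$ terms, and it equals $\sum_{i\le k}H^\ep_i$ when the curves are constant.

The maximizers in \eqref{E.comp} are tight. Indeed, admissibility forces $\ep e^{2\beta z_l}\le te^{2\beta y}$, so $F(\bz)\le\sum_lH_1^\ep(z_l)$ is bounded above by a tight variable. Meanwhile $d_N(\bz,\ep;y^k,t)\le\sum_ld_N(z_l,\ep;y,t)$, which by (A) tends to $-\infty$ as $|\bz|\to\infty$, uniformly in large $N$.

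Now fix finitely many points $x$ and a countable set of times that includes a sequence $\ep\downarrow0$. Apply the above to each $B^x$, with all times increased by $j/N$, so that the cuts fall on the same lines of $B$ for every $x$. Take a joint subsequential limit of $\cL_N$ and all the melons, and call it $(\Lc,(A^{x,t})_{x,t})$. For each $\ep$, the family $(A^{x,\ep})_x$ is independent of $\Lc$ at times $\ge\ep$. Put
$$\Gamma_k^{x,\ep}=\sum_{i\le k}A_i^{x,\ep}(0)+\frac k2\log(4\pi\ep).$$
Pass to the limit in \eqref{E.comp}, using \eqref{E.F}, Lemma~\ref{L.multi} and \eqref{E.shift}, and rewrite $\cC$ in terms of $\Lc$. By \eqref{E.sheet}, we obtain for all $y$
\begin{equation}\label{E.key}
\Bigl|\sum_{i\le k}A^{x,t}_i(y/t)-\frac{ky^2}t-\Gamma_k^{x,\ep}-\cS^k_\ep(x;x+y,t)\Bigr|\le k^2\max_{i\le k}\osc A_i^{x,\ep}.
\end{equation}
By \eqref{E.A}, the right side tends to $0$ in probability as $\ep\downarrow0$.

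\step2 We prove Theorems~\ref{T.sheet} and~\ref{T.airy}. The short-period limit \cite[Theorem 1.13]{DSYZ26} states that $(R\Ap_i(0)+\frac12\log(4\pi R^3))_i\Rightarrow(\cG_i)_i$ as $R\downarrow0$. Thus $(\Gamma_k^{x,\ep})_k\Rightarrow(\cG_1+\dots+\cG_k)_k$.

We upgrade this to convergence in probability. For $\ep'<\ep$, apply \eqref{E.key} with $(\ep',\ep,0)$ in place of $(\ep,t,y)$. This gives $\Gamma_k^{x,\ep}=\Gamma_k^{x,\ep'}+D_{\ep',\ep}+o(1)$ in probability, where $D_{\ep',\ep}$ is independent of $\Gamma_k^{x,\ep'}$. As $\ep',\ep\downarrow0$, the characteristic functions of $\Gamma_k^{x,\ep}$ and $\Gamma_k^{x,\ep'}$ have the same limit, which is nonzero near the origin. So the characteristic function of $D_{\ep',\ep}$ tends to $1$ near the origin, and $D_{\ep',\ep}\to0$ in probability.

Hence $\Gamma_k^{x,\ep}$ converges in probability to a limit $\cG^x_1+\dots+\cG^x_k$. Each $\cG^x$ has the law of $\cG$, and the family $(\cG^x)_x$ is independent of $\Lc$.

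By \eqref{E.key}, $\cS^k_\ep(x;\cdot,t)$ converges uniformly, in probability, along our sequence. This is a statement about $\Lc$ alone, and the sequence was arbitrary, so Theorem~\ref{T.sheet} follows. Taking differences in $k$, we also get
\begin{equation}\label{E.final}
A_k^{x,t}(y/t)=\cS_k(x;x+y,t)+y^2/t+\cG_k^x .
\end{equation}
With \eqref{E.A}, this is Theorem~\ref{T.airy}.

\step3 We prove Theorem~\ref{T.kpz}. By translation invariance we may take $y=0$. Fix $x_1<\dots<x_p$. The melon of $B^{x_i}$ above has $m_i=t\beta^{-3}+2x_i\beta^{-2}+O(1)$ lines, and its top line is the same line of $B$ for every $i$. The point $u=t$ corresponds to $z=-x_i/t+o(1)$. The centering there is
$$2\beta^{-1/2}\sqrt{tm_i}+o(1)=2t\beta^{-2}+2x_i\beta^{-1}-x_i^2/t+o(1).$$
So Proposition~\ref{P.kpz} gives
\begin{equation}\label{E.last}
\bigl(A_1^{x_i,t}(-x_i/t)-x_i^2/t\bigr)_i\overset d=\bigl(\log\cZ(2t,2x_i)+t/12+g_i\bigr)_i .
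\end{equation}

First use \eqref{E.last} with $t=\ep\downarrow0$. By the chaos expansion, $\sqrt{4\pi\ep}\,e^{x^2/\ep}\cZ(2\ep,2x)\to1$ in $L^2$; see \cite{ACQ11}. Together with the oscillation bound in \eqref{E.A}, this shows that $(\Gamma_1^{x_i,\ep})_i\Rightarrow(g_i)_i$. So the $\cG_1^{x_i}$ are independent standard Gumbel variables.

For fixed $t$, \eqref{E.final} and \eqref{E.last} now give
$$\bigl(\cS_1(x_i;0,t)+\cG_1^{x_i}\bigr)_i\overset d=\bigl(\log\cZ(2t,2x_i)+t/12+g_i\bigr)_i .$$
On each side the Gumbel vector is independent of the other summand. Its characteristic function $\prod_i\Gamma(1-\im\xi_i)$ has no zeros, so it can be cancelled. \qed

\end{document}
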